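\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\usepackage[hidelinks]{hyperref}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}{\z@}{1.5ex}{-1em}{\normalfont\bfseries}}
\makeatother

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fd}[1]{k\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\trdeg}{trdeg}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[The Kawaguchi-Silverman conjecture at very general points]{The Kawaguchi-Silverman conjecture over function fields holds at very general points}
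\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be any dominant rational self-map of a projective variety $X$ over the function field of a complex curve. We determine the arithmetic degree of every algebraic point outside a fixed countable union of proper subvarieties of $X$. It equals the first dynamical degree of $f$ relative to a constant quotient. If $f$ has no constant quotient of positive dimension, this is the equality predicted by Kawaguchi and Silverman. The proof rests on a Liouville inequality, with optimal exponent, for the degrees of the iterates of a curve. The formula for the arithmetic degree also holds in positive characteristic. Points on the exceptional subvarieties are not treated.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f:X\dashrightarrow X$ be a dominant rational self-map of a normal, geometrically integral projective variety of positive dimension over a number field or a function field $K$. Fix an ample divisor $H$ with height function $h$, and put $\deg f^m=(f^m)^*H\cdot H^{\dim X-1}$, computed on the graph of $f^m$. The first dynamical degree of $f$ and the arithmetic degree of a point $x\in X(\overline K)$ with well-defined orbit are
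$$
\lambda_1(f)=\lim_{m\to\infty}(\deg f^m)^{1/m},\qquad
\alpha_f(x)=\lim_{m\to\infty}\max\{1,h(f^m(x))\}^{1/m}.
$$
Over number fields, Kawaguchi-Silverman~\cite{KS} conjectured that the second limit exists, and that it equals the first when the orbit is Zariski dense. See~\cite{Mat} for a survey. Matsuzawa-Wang~\cite{MW} proved the equality for generic orbits of $1$-cohomologically hyperbolic maps. For an arbitrary map, Matsuzawa-Xie~\cite{MX} found points with arithmetic degree as close to $\lambda_1(f)$ as one likes.

From now on $K=\C(B)$ for a smooth projective curve $B$. Here the literal statement fails, since the constant points of a constant map have orbits of bounded height. The problem is whether this is the only source of failure. We call $q:X\dashrightarrow Y_K$ a \textit{constant quotient} if $q$ is dominant, $Y$ is a complex projective variety, and $q\circ f=g\circ q$ for a dominant rational self-map $g$ of $Y$ over $\C$. We allow $Y$ to be a point, and then put $\lambda_1(g)=1$.

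Orbits of \textit{bounded} height were related to constant dynamics by Benedetto~\cite{Ben} and Baker~\cite{Bak} on the line, by Chatzidakis-Hrushovski~\cite{CH} in higher dimension, and by Gauthier-Vigny~\cite{GV} for polarized endomorphisms. When $f$ is not polarized, an unbounded orbit can still grow more slowly than $\lambda_1(f)^m$. The closest earlier work on this question is that of Matsuzawa-Sano-Shibata~\cite{MSS}. They bound the growth of heights by $\lambda_1(f)$, give a sufficient condition for equality, and construct many points at which it holds. For further work on heights along orbits see~\cite{Xie,HS}. Our main result treats all algebraic points at once, apart from those on countably many fixed subvarieties. The relative degree $\lambda_1(f|q)$ in its statement is recalled in Section~\ref{sec:proof}.

\begin{maintheorem}\label{thm}
There is a countable union $Z$ of proper closed subvarieties of $X$ with the following property. For every $x\in X(\overline K)\setminus Z$ the orbit is well defined, the limit $\alpha_f(x)$ exists, and there is a constant quotient $q:X\dashrightarrow Y_K$ with $q(x)\in Y(\C)$ such that
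$$
\alpha_f(x)=\lambda_1(f|q),\qquad \lambda_1(f)=\max\{\alpha_f(x),\lambda_1(g)\}.
$$
If every constant quotient is a point, there is moreover a constant $\varepsilon>0$ such that, for the height of a projective model,
\begin{equation}\label{eq:height}
h(f^m(x))\ \geq\ \frac{\varepsilon\,\deg f^m}{[K(x):K]^{\dim X+1}\,h(x)^{\dim X}}
\qquad\text{for all }x\notin Z,\ m\geq0 .
\end{equation}
\end{maintheorem}

Thus $\alpha_f(x)=\lambda_1(f)$ for every $x\notin Z$ unless a positive-dimensional constant quotient has the same first dynamical degree as $f$. Only the position of $x$ in $X$ is restricted. The curve defined by $x$ in a model of $X$ need not be a complete intersection, and its iterates may all meet the indeterminacy locus.

This falls short of the full conjecture. We prove nothing about a point of $Z$ whose orbit is dense, and nothing over number fields or countable fields of constants.

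Theorem~\ref{thm} follows from a statement about curves. Let now $X\subset\PP^s$ be a normal \textit{complex} projective variety of dimension $n$ with hyperplane class $H$, and let $f$ be a dominant rational self-map given by forms of degree $a$. Choose a countable algebraically closed field $k\subset\C$ over which $X$ and these forms are defined. An irreducible curve $C\subset X$ is \textit{$k$-dense} if no proper subvariety defined over $k$ contains it. Every curve through a very general point is $k$-dense. With $\nu$ the normalization of $C$, put
$$
d_m(C)=\deg\,(f^m\circ\nu)^*H .
$$

\begin{maintheorem}\label{thm:curves}
For every $k$-dense curve $C$ there is an $f$-invariant rational fibration $\pi:X\dashrightarrow Y$ over $k$ which contracts $C$ and has the following property. Let $V$ be the fibre containing $C$, let $r=\dim V$, and let $\deg_Vf^m=(f^m|_V)^*H\cdot H^{r-1}$. Then for all $m\geq0$
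\begin{equation}\label{eq:liouville}
\frac{\deg_Vf^m}{c\,(\deg C)^{r-1}}\ \leq\ d_m(C)\ \leq\ r\,\deg C\cdot\deg_Vf^m,
\qquad c=\bigl(2(3a)^{n-1}\bigr)^n .
\end{equation}
In particular $d_m(C)^{1/m}\to\lambda_1(f|\pi)$. If $f$ is primitive, that is, it preserves no fibration with $0<\dim Y<n$, then every $k$-dense curve grows at the rate $\lambda_1(f)$.
\end{maintheorem}

Saleh-Yap~\cite{SY} ask about the corresponding growth rate of the reduced curves $f^m(C)$. In Section~\ref{sec:images} we determine it for $k$-dense $C$ when $f$ is birational or $C$ depends on at least $n$ parameters. There we also show that the exponent $r-1$ cannot be lowered.

\paragraph{Sketch of the proof}
The conjugates of $C,f(C),\ldots,f^{n-1}(C)$ under $\Aut(\C/k)$ form covering families. The functions constant on them define the invariant fibration $\pi$. We join two independent generic points of a fibre by a chain of at most $3^{n-1}$ such curves. Along each curve of the chain, the multiplicity of a divisor drops by at most its degree on that curve. This bounds the volume of any nef divisor on any birational model of the fibre. Applied to a weighted sum of $H$ and $(f^m)^*H$, it gives \eqref{eq:liouville}.

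Quotients by chains of curves go back to Campana~\cite{Cam}. Bounding volumes through multiplicities along chains is the method of Nadel~\cite{Nad} and Koll\'ar-Miyaoka-Mori~\cite{KMM} for Fano manifolds; see also~\cite{HK} and~\cite[\S2]{BDPP}. We need bounds that do not depend on the birational model, because the model changes with $m$, so we prove the required versions in full.

\section{A dense curve determines an invariant fibration}\label{sec:fibration}

In Sections~\ref{sec:fibration}-\ref{sec:degrees} we keep the notation of Theorem~\ref{thm:curves} and write $G=\Aut(\C/k)$. Points and subvarieties are complex unless stated otherwise.

\paragraph{Generic points.}
For a subvariety or a point $A$, let $\fd A$ be its field of definition over $k$. It is finitely generated over $k$, and it is the fixed field of the stabilizer of $A$ in $G$. Its algebraic closure in $\C$ is denoted by $k_A$, and that of $\fd A\,\fd{A'}$ by $k_{A,A'}$.

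Let $k'\subset\C$ be a countable algebraically closed extension of $k$. The smallest $k'$-subvariety containing a point $y$ is written $\loc(y/k')$. It is irreducible, and its dimension is the transcendence degree of $y$ over $k'$. We say that $y$ is \textit{generic in $A$ over $k'$} if $A=\loc(y/k')$. Every irreducible $k'$-variety has such points, and any two are conjugate under $\Aut(\C/k')$. A \textit{generic point}, without qualification, is a point generic in $X$ over $k$. All but countably many points of a $k$-dense curve are generic.

\paragraph{The field of first integrals.}
The map $f$ is defined and quasi-finite at each generic point and sends it to a generic point. Hence the closure $C_j$ of $f^j(C)$ is a $k$-dense curve for every $j\geq0$. Restriction to $C_j$ is a homomorphism of fields $k(X)\to\C(C_j)$. Put
$$
F_j=\{\phi\in k(X):\ \phi\text{ is constant on each of }C_0,\ldots,C_j\}.
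$$
This is an intersection of preimages of $\C$ under such homomorphisms. So it is a subfield which is algebraically closed in $k(X)$.

\begin{lemma}\label{lem:field}
The field $F=F_{n-1}$ satisfies $f^*F\subset F$ and $\trdeg_kF\leq n-1$.
\end{lemma}

\begin{proof}
A function $\phi$ is constant on $C_{i+1}$ exactly when $f^*\phi$ is constant on $C_i$. Therefore
\begin{equation}\label{eq:recursion}
F_{j+1}=F_0\cap(f^*)^{-1}(F_j).
\end{equation}
It follows that the sequence $F_0\supset F_1\supset\cdots$ is stationary from the first equality on. Each strict inclusion lowers the transcendence degree, as the fields are algebraically closed in $k(X)$. Since $F_0\neq k(X)$, we have $\trdeg_kF_0\leq n-1$ for the same reason. Thus $F_n=F_{n-1}$, and \eqref{eq:recursion} gives $f^*F\subset F$.
\end{proof}

\paragraph{The fibres.}
Let $Y$ be a normal projective model of $F$ over $k$. The inclusions $F\subset k(X)$ and $f^*F\subset F$ give dominant rational maps $\pi:X\dashrightarrow Y$ and $g:Y\dashrightarrow Y$ with $\pi\circ f=g\circ\pi$. The generic fibre of $\pi$ is geometrically irreducible, of dimension $r=n-\dim Y\geq1$.

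For a generic point $y$, let $V_y$ be the closure of the fibre of $\pi$ through $y$. Comparing transcendence degrees gives
\begin{equation}\label{eq:fibre}
V_y=\loc(y/k_{\pi(y)}).
\end{equation}
The group $G$ permutes these fibres transitively.

Let $\mathcal C$ be the set of all $G$-conjugates of $C_0,\ldots,C_{n-1}$. Its members are $k$-dense, and $F$ consists exactly of the functions in $k(X)$ which are constant on each of them. In particular, a member of $\mathcal C$ through a generic point $y$ lies in $V_y$.

\section{The fibres are connected by short chains}\label{sec:chains}

\paragraph{The distance.}
A \textit{chain of length $N$} from $x$ to $y$ consists of generic points $x=x_0,\ldots,x_N=y$ and curves $\Gamma_1,\ldots,\Gamma_N\in\mathcal C$ with $x_{i-1},x_i\in\Gamma_i$. The map $\pi$ takes the same value at all $x_i$, and the whole chain lies in $V_x$.

Let $\dist(x,y)$ be the least length of a chain from $x$ to $y$, or $\infty$ if there is none. This function is symmetric and $G$-invariant, and it satisfies the triangle inequality. We measure how far chains reach by
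$$
\rho_N=\max\{\dim\loc(y/k_x):\ \dist(x,y)\leq N\}.
$$
Then $1\leq\rho_1\leq\rho_2\leq\cdots\leq n$.

\begin{theorem}\label{thm:chains}
There are generic points $x,y$ with $\dist(x,y)\leq3^{n-1}$ such that $y$ is generic in $V_x$ over $k_x$.
\end{theorem}

\begin{proof}
Two consecutive terms among the $n+1$ integers $\rho_1,\rho_3,\ldots,\rho_{3^n}$ agree. So $\rho_N=\rho_{3N}$ for some $1\leq N\leq3^{n-1}$. Choose $x,y$ with $\dist(x,y)\leq N$ such that $A=\loc(y/k_x)$ has dimension $\rho_N$. We must show that $A=V_x$.

We first prove that, for $\sigma\in G$ and a generic point $z$,
\begin{equation}\label{eq:defined}
\dist(\sigma x,z)\leq2N\quad\Longrightarrow\quad\sigma A\text{ is defined over }k_z .
\end{equation}
By conjugation we may take $\sigma=1$. Let $y'$ be generic in $A$ over $k_{x,z}$. It is conjugate to $y$ over $k_x$, so $\dist(x,y')\leq N$ and $\dist(z,y')\leq3N$. The irreducible variety $\loc(y'/k_z)$ therefore has dimension at most $\rho_{3N}=\dim A$. It contains $A=\loc(y'/k_{x,z})$, so it equals $A$. This proves \eqref{eq:defined}.

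Next suppose that $\sigma\in G$ fixes $y$. Then $\dist(\sigma x,x)\leq2N$, so $\sigma A$ is defined over $k_x$ by \eqref{eq:defined}. Since $\sigma A$ contains $y$, it contains $A$, and hence $\sigma A=A$. Passing to fixed fields gives
\begin{equation}\label{eq:rational}
\fd A\subset\fd y .
\end{equation}

Thus every element of $\fd A$ is a value $\phi(y)$ with $\phi\in k(X)$. We claim that $\phi\in F$. Let $\Gamma\in\mathcal C$. Choose a generic point $z$ on $\Gamma$, and then a point $w$ generic in $\Gamma$ over $k_{\Gamma,z}$. As $\Gamma$ is $k$-dense, $w$ is a generic point, so $w=\sigma y$ for some $\sigma\in G$. We have $\dist(\sigma x,z)\leq N+1\leq2N$, and \eqref{eq:defined} yields
$$
\phi(w)=\sigma(\phi(y))\in\fd{\sigma A}\subset k_z .
$$
A nonconstant function on $\Gamma$ defined over $k_{\Gamma,z}$ takes a transcendental value over this field at $w$. So $\phi$ is constant on $\Gamma$, which proves the claim.

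Consequently $A$ is defined over $k_{\pi(y)}$. It contains $y$, so it contains $V_y$ by \eqref{eq:fibre}. Conversely, $V_y=V_x$ is defined over $k_x$ and contains $y$, so it contains $A$.
\end{proof}

\section{Degrees on the curves control the degree on a fibre}\label{sec:degrees}

\paragraph{Multiplicities along a covering curve.}
The following form of the estimate in~\cite{Nad,KMM} applies to curves of any genus and to arbitrary complex divisors.

\begin{lemma}\label{lem:mult}
Let $W$ be a projective variety over a countable algebraically closed field $k'\subset\C$, and let $\Gamma\subset W$ be a $k'$-dense curve. Let $D$ be an effective Cartier divisor on $W$, defined over $\C$. Then $D\cdot\Gamma\geq0$, and
$$
\mult_xD\leq\mult_{x'}D+D\cdot\Gamma
$$
for all points $x,x'\in\Gamma$ at which $W$ is smooth.
\end{lemma}

\begin{proof}
Spread out the normalization of $\Gamma$. We obtain a smooth projective family of curves $\mathcal G\to T$ over a smooth $k'$-variety, a $k'$-morphism $u:\mathcal G\to W$, and a point $t$ generic in $T$ over $k'$ such that $\mathcal G_t\to\Gamma$ is the normalization. The morphism $u$ is dominant because $\Gamma$ is $k'$-dense.

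Let $b$ be the multiplicity of $u^*D$ along $\mathcal G_t$, and let $I$ be the ideal sheaf of this fibre. The section defining $u^*D$ has a nonzero leading term in
$$
H^0\bigl(\mathcal G_t,\ I^b/I^{b+1}\otimes u^*\mathcal O_W(D)\bigr).
$$
The bundle $I^b/I^{b+1}$ is trivial. So the leading term has a nonzero component which is a section of a line bundle of degree $D\cdot\Gamma$. This shows $D\cdot\Gamma\geq0$. At a point of $\mathcal G_t$ above $x$, the divisor $u^*D$ has multiplicity at least $\mult_xD$. Every component of the leading term therefore vanishes there to order at least $\mult_xD-b$. Hence
\begin{equation}\label{eq:leading}
\mult_xD\leq b+D\cdot\Gamma .
\end{equation}

By generic smoothness, $u$ is smooth on a dense open subset defined over $k'$. This subset meets $\mathcal G_t$, since $t$ is generic. Smooth pullback preserves multiplicities, so $b$ is the multiplicity of $D$ at a general point of $\Gamma$. By semicontinuity $b\leq\mult_{x'}D$.
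\end{proof}

\paragraph{Degrees of a rational map.}
Let $\varphi:X\dashrightarrow\PP^l$ be any rational map defined over $k$. For $\Gamma\in\mathcal C$, let $\deg_\Gamma\varphi$ be the degree of the pullback of $\mathcal O(1)$ to the normalization of $\Gamma$.

For a fibre $V=V_x$, let $W\subset V\times\PP^l$ be the closure of the graph of $\varphi|_V$. Write $H$ and $M$ for the pullbacks to $W$ of the two hyperplane classes, and put
$$
\deg_V\varphi=M\cdot H^{r-1}.
$$
Both degrees are invariant under $G$. In particular, the second does not depend on the generic point $x$.

The variety $W$ is defined over $k'=k_{\pi(x)}$. By \eqref{eq:fibre}, a generic point $w$ with $\pi(w)=\pi(x)$ is generic in $V$ over $k'$. So $V$ is smooth at $w$ and $W\to V$ is an isomorphism near $w$. We regard such points as points of $W$, and identify a curve $\Gamma\in\mathcal C$ through one of them with its strict transform. It is $k'$-dense in $W$, and
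$$
M\cdot\Gamma=\deg_\Gamma\varphi,\qquad H\cdot\Gamma=\deg\Gamma .
$$

\begin{theorem}\label{thm:comparison}
Let $e,d$ be positive integers such that $\deg\Gamma\leq e$ and $\deg_\Gamma\varphi\leq d$ for all $\Gamma\in\mathcal C$. Then
$$
\deg_V\varphi\leq(2\cdot3^{n-1})^r\,e^{r-1}d .
$$
In the other direction, $\deg_\Gamma\varphi\leq r\,\deg\Gamma\cdot\deg_V\varphi$ for every $\Gamma\in\mathcal C$.
\end{theorem}

\begin{proof}
Put $N=3^{n-1}$. Take $x,y$ from Theorem~\ref{thm:chains}, a chain of length at most $N$ joining them, and the graph $W$ over $V=V_x$. The divisor
$$
L=eM+dH
$$
is nef, and it has degree at most $2ed$ on each curve of the chain. We claim that
\begin{equation}\label{eq:volume}
L^r\leq\mu^r,\qquad\text{where }\mu=2Ned .
\end{equation}

Suppose not. By asymptotic Riemann-Roch, $h^0(W,jL)=L^rj^r/r!+O(j^{r-1})$. Vanishing to order greater than $j\mu$ at the smooth point $x$ imposes at most $\mu^rj^r/r!+O(j^{r-1})$ linear conditions. The variety $W$, the divisor $L$ and these conditions are defined over $k_x$. So for large $j$ there is a divisor $D\in|jL|$, defined over $k_x$, with $\mult_xD>j\mu$. Applying Lemma~\ref{lem:mult} to each curve of the chain gives
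$$
\mult_yD\geq\mult_xD-N\cdot2jed>0 .
$$
This is impossible, since $y$ is generic in $W$ over $k_x$. Hence \eqref{eq:volume} holds.

Every term in the binomial expansion of $L^r$ is nonnegative, so
$$
r\,e\,d^{r-1}\,M\cdot H^{r-1}\leq L^r\leq(2Ned)^r .
$$
This proves the first inequality.

For the second, take the fibre $V$ which contains $\Gamma$. Siu's criterion~\cite[Theorem~2.2.15]{Laz} says that a difference $P-Q$ of nef $\mathbb Q$-divisors on an $r$-dimensional projective variety is big if $P^r>rP^{r-1}\cdot Q$. As $H^r\geq1$, the divisor $\tau H-M$ is big for every rational $\tau>r\,M\cdot H^{r-1}$. By Lemma~\ref{lem:mult} it has nonnegative degree on $\Gamma$. Letting $\tau$ decrease to $r\deg_V\varphi$ finishes the proof.
\end{proof}

\section{Passage to function fields and proof of the main theorems}\label{sec:proof}

\paragraph{Relative dynamical degrees.}
We use the following results of Dinh-Nguy\^en~\cite{DN}, which Dang~\cite{Dang} and Truong~\cite{Tru} proved in any characteristic. Let $\pi:X\dashrightarrow Y$ be dominant with positive-dimensional fibres, and suppose that $\pi\circ f=g\circ\pi$. For a very general fibre $V$ the limit
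$$
\lambda_1(f|\pi)=\lim_{m\to\infty}(\deg_Vf^m)^{1/m}
$$
exists, is at least $1$, and is a birational invariant. It satisfies the product formula
\begin{equation}\label{eq:product}
\lambda_1(f)=\max\{\lambda_1(g),\lambda_1(f|\pi)\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Take the fibration $\pi$ of Section~\ref{sec:fibration}. The forms of degree $a$ which define $f$ do not all vanish on the $k$-dense curve $C_m$. Hence $d_{m+1}(C)\leq a\,d_m(C)$. Since $C$ dominates $C_j$, we get for $0\leq j\leq n-1$
$$
\deg C_j\leq d_j(C)\leq a^{n-1}\deg C,\qquad
\deg_{C_j}f^m\leq d_{m+j}(C)\leq a^{n-1}d_m(C).
$$
The same bounds hold for the conjugates of $C_j$. Apply Theorem~\ref{thm:comparison} with $\varphi=f^m$, $e=a^{n-1}\deg C$ and $d=a^{n-1}d_m(C)$. Its first inequality reads
$$
\deg_Vf^m\leq\bigl(2(3a)^{n-1}\bigr)^r(\deg C)^{r-1}d_m(C),
$$
which gives the lower bound in \eqref{eq:liouville}. Its second inequality, for $\Gamma=C$, is the upper bound. Taking $m$-th roots gives the limit. If $f$ is primitive, then $Y$ is a point because $\dim Y\leq n-1$.
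\end{proof}

\paragraph{The model.}
We return to a variety $X$ over $K=\C(B)$. Choose a normal complex projective variety $\mathcal X\subset\PP^s$ with a morphism $\beta:\mathcal X\to B$ whose generic fibre is $X$. The map $f$ is a dominant rational self-map of $\mathcal X$ over the identity of $B$. By \eqref{eq:product} for $\beta$, its first dynamical degrees on $X$ and on $\mathcal X$ agree.

A constant quotient $q$ is the same as an equivariant rational map $\pi:\mathcal X\dashrightarrow Y$ for which $(\beta,\pi):\mathcal X\dashrightarrow B\times Y$ is dominant. We put $\lambda_1(f|q)=\lambda_1(f|\pi)$.

The closure of a point $x\in X(\overline K)$ is a curve $C_x\subset\mathcal X$ of degree $[K(x):K]$ over $B$. The height of the model is given along a well-defined orbit by
\begin{equation}\label{eq:model-height}
h(f^m(x))=\frac{d_m(C_x)}{[K(x):K]} .
\end{equation}
Any other ample height gives the same arithmetic degree.

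\begin{proof}[Proof of Theorem~\ref{thm}]
Choose a countable algebraically closed field $k$ over which $\mathcal X$, $B$, $\beta$ and $f$ are defined. There are countably many proper $k$-subvarieties of $\mathcal X$. Let $Z\subset X$ be the union of their generic fibres over $B$.

If $x\notin Z$, then $C_x$ and all its iterates are $k$-dense. None of them lies in the indeterminacy locus of $f$, so the orbit of $x$ is well defined. Let $\pi:\mathcal X\dashrightarrow Y$ be the fibration given by Theorem~\ref{thm:curves} for $C_x$. It contracts $C_x$ to a point $\eta$ which is generic in $Y$ over $k$. The closure of the image of $(\beta,\pi)$ is a $k$-subvariety containing $B\times\{\eta\}$, so it is all of $B\times Y$. Thus $\pi$ defines a constant quotient $q$ with $q(x)=\eta\in Y(\C)$. Theorem~\ref{thm:curves} and \eqref{eq:model-height} give $\alpha_f(x)=\lambda_1(f|q)$. The formula for $\lambda_1(f)$ is then \eqref{eq:product}.

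Suppose finally that every constant quotient is a point. Then $V=\mathcal X$ and $r=\dim X+1$ for every $x\notin Z$. Choose $b>0$ such that $bH$ minus a fibre of $\beta$ is ample. Then $b\deg_{\mathcal X}f^m\geq\deg f^m$, where the right side is computed on $X$ with the restriction of $H$. Now \eqref{eq:height} follows from \eqref{eq:liouville} and \eqref{eq:model-height}, with $\varepsilon=1/(bc)$.
\end{proof}

\begin{remark}
Every value $\lambda_1(f|q)$ occurs, however much $Z$ is enlarged by countably many subvarieties. Indeed, pass to a smooth model on which $\pi$ is a morphism. In a component of a very general fibre, take a very general complete intersection curve. It dominates $B$ and misses the indeterminacy loci of the restrictions of all $f^m$ to the fibre. So its degrees $d_m$ are comparable to $\deg_Vf^m$. It follows that the equality $\alpha_f(x)=\lambda_1(f)$ holds outside a countable union of proper subvarieties \textit{if and only if} $\lambda_1(f|q)=\lambda_1(f)$ for every constant quotient $q$.
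\end{remark}

\subsection{Reduced images and the optimal exponent}\label{sec:images}

We use the notation of Theorem~\ref{thm:curves} again. Let $e_m$ be the degree of the map $f^m:C\dashrightarrow C_m$, so that $d_m(C)=e_m\deg C_m$. A $k$-dense curve always satisfies $\trdeg_k\fd C\geq n-1$. One more parameter is enough to bound $e_m$.

\begin{theorem}\label{thm:images}
Let $C$ be $k$-dense. If $f$ is birational or $\trdeg_k\fd C\geq n$, then $e_m\leq(\deg C)^2$ for all $m$. In particular $(\deg C_m)^{1/m}\to\lambda_1(f|\pi)$.
\end{theorem}

\begin{proof}
If $f$ is birational, then $e_m=1$. In the other case let $x$ be generic in $C$ over $k_C$. The field $k_{C,x}$ has transcendence degree at least $n+1$ over $k$, while $k_x$ has transcendence degree $n$. So there is an automorphism $\sigma$ of $\C$ over $k_x$ with $\sigma C\neq C$.

The fibre of $C\dashrightarrow C_m$ through $x$ consists of $e_m$ distinct generic points. They are defined over $k_x$, because $f^m$ has a finite fibre over the generic point $f^m(x)$. Hence they lie on both $C$ and $\sigma C$, and B\'ezout's theorem gives $e_m\leq(\deg C)^2$.
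\end{proof}

Some hypothesis is needed. Let $f$ be the endomorphism of $\PP^2=\operatorname{Sym}^2\PP^1$ induced by a self-map of $\PP^1$ of degree $a\geq2$. It sends each line $\{p\}+\PP^1$ to a line of the same kind. For these curves $d_m(C)=a^m$, but $\deg C_m=1$.

\begin{remark}
The exponent $r-1$ in \eqref{eq:liouville} is optimal. Let $n\geq2$, and let $A\in\operatorname{GL}_n(\Z)$ have irreducible characteristic polynomial and a real eigenvalue $\lambda>1$ exceeding all others in modulus. The companion matrix of $t^n-t-1$ is an example. Let $f$ be the monomial self-map of $\PP^n$ defined by $A$.

For a primitive vector $v\in\Z^n$, let $C$ be the closure of the translate of $t\mapsto t^v$ by a generic point. Then $d_m(C)\asymp\|A^mv\|$ and $\deg f^m\asymp\lambda^m$, with constants independent of $v$ and $m$. A function in $F$ is invariant under the one-parameter subgroups given by $v,Av,\ldots,A^{n-1}v$. These generate the torus, so $r=n$.

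As $m\to\infty$, the ratio $\|A^mv\|/\lambda^m$ tends to $|\ell(v)|$ for a real linear form $\ell$ which vanishes on no nonzero integer vector. By Dirichlet's approximation theorem, $|\ell(v)|=O(\|v\|^{1-n})$ for infinitely many primitive $v$. For these curves and large $m$, the lower bound in \eqref{eq:liouville} is attained up to a constant.
\end{remark}

\section{Appendix: constant fields of characteristic \texorpdfstring{$p$}{p}}

Replace $\C$ by an uncountable algebraically closed field of characteristic $p>0$. Theorem~\ref{thm:curves} remains true if $c$ is allowed to depend on $C$. As a result, Theorem~\ref{thm} remains true with the exception of the uniform bound \eqref{eq:height}. We did not use resolution of singularities in their proofs, and the proof of Siu's criterion in~\cite{Laz} does not depend on the characteristic. Two steps need to be changed.

\paragraph{Fields of definition.}
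The fixed field of the stabilizer of $y$ is now the perfect closure of $\fd y$. In place of \eqref{eq:rational}, each element of $\fd A$ has a $p^j$-th power in $\fd y$ for some $j$. The proof of Theorem~\ref{thm:chains} shows that this power is the value of a function in $F$. So $A$ is still defined over $k_{\pi(y)}$, and the theorem follows as before.

The generic fibre of $\pi$ is geometrically irreducible but may be geometrically nonreduced. We give $V_y$ its reduced structure. This changes relative degrees by a factor independent of $m$.

\paragraph{Multiplicities.}
In Lemma~\ref{lem:mult}, the inequalities $D\cdot\Gamma\geq0$ and \eqref{eq:leading} still hold, but generic smoothness may fail. Fix the chain of Theorem~\ref{thm:chains}. For each of its curves $\Gamma_i$, choose once and for all a family $u:\mathcal G\to V$ as in that lemma, and a point $\xi\in\mathcal G_t$ above $x_i$. For any graph $W$, the map $u$ lifts to $W$ after shrinking $T$ over $k'$. The local rings at $\xi$ and $x_i$ are unaffected.

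The order of vanishing at $\xi$ restricts to a positive multiple of a divisorial valuation on the function field of $V$, centred at the smooth point $x_i$. By the Izumi-Rees theorem~\cite{Rees}, such a valuation is bounded on the local ring by a constant times the order of vanishing at $x_i$. Thus there is a positive integer $\kappa$, depending only on the chain and the chosen families, with
$$
b\leq\mult_\xi u^*D\leq\kappa\mult_{x_i}D
$$
for all $W$ and $D$. Together with \eqref{eq:leading} this gives
$$
\mult_{x_{i-1}}D\leq\kappa\mult_{x_i}D+D\cdot\Gamma_i .
$$
The proof of Theorem~\ref{thm:comparison} now applies with $\mu=2(1+\kappa+\cdots+\kappa^{N-1})ed$. Since $\kappa$ does not depend on $m$, the growth rates in Section~\ref{sec:proof} are unchanged.

\end{document}
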